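\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it Step #1.}}

\begin{document}
\title[Columnar phases of sliding molecules]{Columnar phases and chiral resolution in systems of sliding molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the high-density phases of planar lattice gases of rigid molecules which have a continuum of ground states, because rows of molecules slide at no cost. The molecules are translates of a polyomino whose sliding rows do not interlock. We prove that every periodic Gibbs state is a mixture of finitely many columnar phases, and that only the rows with the cheapest gaps can occur. Neither a symmetry of the molecule nor reflection positivity is used. As a consequence, the hard-core gas of a lattice-convex tile has a phase transition if and only if the tile is not a straight bar. The theorem extends to mixtures of shapes that do not fit together, and gives the spontaneous resolution of racemic mixtures of sliding chiral molecules.
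\end{abstract}
\maketitle

\section*{Introduction}
We study a two-dimensional gas of rigid molecules. A molecule is an integer translate of one of finitely many polyominoes, and molecules may not overlap. In units of the temperature, a configuration which leaves a set $V$ of sites uncovered has energy
\begin{equation}\label{energy}
\mu\,\#V+J\Per(V),\qquad J\ge0 .
\end{equation}
The second term is the contact energy used by Szabelski and Woszczyk \cite{SW} to model the separation of enantiomers on a surface. The first is a chemical potential. For $J=0$ we have the hard-core lattice gas.

Braides, Garroni and Palombaro \cite{BGP} analysed each of the two terms at zero temperature for an L-shaped molecule and its mirror image. Their description by macroscopic phases rests on the fact that these molecules tile the plane in only eight ways. They observe that it breaks down for other molecules, whose tilings consist of stripes that can be shifted independently. The question is then what the phases of such a system are, if it has any.

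In statistical mechanics this degeneracy is called \emph{sliding}. The general crystallization theorems of Jauslin and Lebowitz \cite{JL} and He \cite{He1} exclude it, as does the analysis of lattice discs by Mazel, Stuhl and Suhov \cite{MSS}. Sliding was at one time expected to destroy order. Hadas and Peled \cite{HP}, who review this history, proved instead that $2\times2$ squares form four \emph{columnar} phases, in which the stripes are ordered but the positions along them are not. Their proof relies on reflection positivity, as does a recent result on plates in three dimensions \cite{He3}. That tool is not available for a molecule of general shape. Even the case of long parallel rectangles is posed as an open problem in \cite{He2}.

We treat molecules of general shape. Their tilings are organized in finitely many \emph{families} of parallel sliding rows. We assume that consecutive molecules in a row can be pulled apart by one step, opening a \emph{gap}. This holds for every lattice-convex molecule and for many others. If there are several shapes, we also assume that mixing them leaves more sites uncovered than the smallest gap.

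Our main result, Theorem \ref{main}, concerns fixed $J$ and large $\mu$. It states that every periodic Gibbs state is a mixture of finitely many columnar phases. Each phase corresponds to a family whose gaps have minimal energy, and is invariant under the sliding step. It follows that the hard-core gas of a lattice-convex tile has a phase transition unless the tile is a straight bar. For a chiral pair satisfying our assumptions, each phase consists almost entirely of one enantiomer.

The difficulty is that two families with different directions may share a tiling, so that no energy barrier separates them. A phase is stabilized only by the entropy of its gaps, whose density is exponentially small in $\mu$. Every other defect must be controlled with a precision finer than this density. Our method is to build a configuration site by site in a generic direction. We show that a defect which is not forced by the preceding molecules costs at least as much as a gap. The weights then become almost those of a Markov process, except in a perfect crystal, where gaps of several families are available at once. We remove this excess by a counting argument: a family must disappear from a strip as many times as it appears, and disappearing is unlikely.

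The resulting Peierls estimate is inserted in Zahradn\'\i k's version of Pirogov--Sinai theory \cite{Z,BI}. One-dimensional reference systems were used in that theory by Jauslin and Lieb \cite{JLi}, for attractive dimers whose two orientations are separated by an energy barrier. Our non-crossing fault lines play the role of the sticks of \cite{HP}.

Section \ref{S1} describes the tilings and their cheapest defects. In Section \ref{S2} we introduce the mesoscopic cells and strips used to recognize a phase. The main theorem is stated and proved in Section \ref{S3}. Section \ref{S4} contains the applications and indicates what remains open.

\section{Geometric setting}\label{S1}
A \emph{polyomino} is a finite subset of $\Z^2$ which is connected by nearest neighbours. We fix a finite set $\T$ of polyominoes with $n$ sites each, no two of which are translates. A \emph{molecule} is a set $T+a$ with $T\in\T$ and $a\in\Z^2$. A \emph{packing} is a set of disjoint molecules. Its uncovered sites are \emph{vacancies}, and it is a \emph{tiling} if there are none.

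In \eqref{energy}, $\Per(V)$ is the number of nearest-neighbour pairs with exactly one site in $V$. Gibbs states are defined by the usual DLR condition. They are \emph{periodic} if they are invariant under a subgroup of $\Z^2$ of finite index. The positive constants $c,C$ may change from line to line and never depend on $\mu$.

\subsection{Tilings by one shape}
Replace the sites by the cells of a hexagonal tessellation in which the neighbours of $0$ are $\pm(1,0),\pm(0,1),\pm(1,1)$. After a linear change of variables the hexagons are regular. Two disjoint molecules \emph{touch} if they share a side of a hexagon.

We identify a tiling $\{T+a:a\in A\}$ with the set $A$. If three of its molecules meet at a point, their positions span a \emph{triangle} of $A$. An edge is a \emph{fault edge} if its two triangles do not form a parallelogram.

\begin{definition}[sliding family]
Let $0,e,v$ be the vertices of a triangle of some tiling by $T\in\T$. Let $\Z u$ be the group of translations preserving the row $S=T+\Z e$, and write $e=ku$ with $k\ge1$. If $k\ge2$ and $a\in\Z^2$, the set of molecules
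\[
q=\{T+a+iu+jv:\ i,j\in\Z\}
\]
is a \emph{(sliding) family}. Its direction is that of $u$, and we set $\Lambda_q=\Z u+\Z v$.
\end{definition}

There are finitely many families. By (i) below, the rows $S+a+jv$ partition $\Z^2$. Hence the tilings made of molecules of $q$, or \emph{$q$-tilings}, are obtained by choosing arbitrary \emph{offsets} $\sigma_j\in\Z/k\Z$ and taking $i\equiv\sigma_j$ in row $j$.

The next lemma is a form of the structure theory of Beauquier and Nivat \cite{BN}. We prove it because we need this precise statement. The count of sign changes in Step 1 is borrowed from a proof of Tutte's embedding theorem \cite{GGT}.

\begin{lemma}\label{tilings}
Let $A$ be a tiling by $T$.
\begin{itemize}
\item[(i)] Its triangles triangulate the plane. The edges of each triangle generate a lattice which is itself a tiling.
\item[(ii)] If $A$ has no fault edge, it is a coset of a lattice. Otherwise it is a $q$-tiling for exactly one family $q$. Its fault edges are then the edges along the rows $j$ with $\sigma_{j-1}-2\sigma_j+\sigma_{j+1}\ne0$.
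\item[(iii)] If $A$ contains a triangle of a $q$-tiling and has no fault edge transversal to $q$, it is a $q$-tiling. Distinct parallel families have no tiling in common.
\end{itemize}
\end{lemma}

\begin{proof}
A hole in $T$ cannot contain a translate of $T$, so the union of the hexagons of $T$ is a closed disc.

\step1 List counterclockwise the maximal arcs along which $T+a$ touches one other molecule, and let $T+a+v_1,\dots,T+a+v_d$ be these molecules. For every linear form $\ell\ne0$ some $\ell(v_i)$ is negative, as one sees by looking below a lowest site of $T+a$. Descending repeatedly, we find that for generic $\ell$ the molecules $T+b$ with $\ell(b)<\ell(a)$ have connected union. So do those with $\ell(b)>\ell(a)$. By the Jordan curve theorem, the cyclic sequence $\ell(v_i)$ changes sign exactly twice.

Averaging over $\ell$, the unsigned angles between consecutive $v_i$ add up to $2\pi$. Since the $v_i$ lie in no closed half-plane, they turn monotonically once around the origin and no angle equals $\pi$. No angle is $0$ either, since a degenerate triangle has an angle $\pi$.

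Map the triangulation dual to the tiling to the plane by sending $T+a$ to $a$. This map is now a local homeomorphism, at bounded distance from the identity. It is therefore an orientation-preserving homeomorphism. Thus the triangles triangulate the plane, and the $v_i$ turn counterclockwise.

\step2 The set $-A$ is also a tiling. Indeed, $g=1_{-A}*1_T$ is at most $1$ because $A-A$ is symmetric, and $g*1_{-T}\equiv n$, so $g\equiv1$. By Step 1 its triangles are the reflections of those of $A$.

Let $\Gamma_v\subset\partial T$ be the arc along which $T$ touches $T+v$. Then $\Gamma_{-v}$ is a translate of $\Gamma_v$ run backwards. Look at a positively oriented triangle $(0,e,v)$, and at its reflection, from each of their vertices. We find that the arcs
\begin{equation}\label{six}
\Gamma_e,\ \Gamma_v,\ \Gamma_{v-e},\ \Gamma_{-e},\ \Gamma_{-v},\ \Gamma_{e-v}
\end{equation}
follow one another cyclically. The turning along opposite arcs cancels, and each junction turns by $\pi/3$. So the six arcs go around $\partial T$ exactly once. Gluing the translates of $T$ by $\Z e+\Z v$ along them gives a connected covering of the plane, that is, a tiling. This proves (i).

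Adding the total turnings of $T+a$ in $A$ and of $T-a$ in $-A$, we get in the same way $4\pi=2d\pi/3$. Hence $d=6$.

\step3 Parametrize $\partial T$ by arc length, with period $2P$. Let $\kappa=\pm1$ be the sign of the turn at a vertex. By \eqref{six}, if $[a,b]$ is a contact arc then the opposite arc is $[a+P,b+P]$. We have $\kappa=1$ at their four endpoints, and
\begin{equation}\label{pal}
\kappa(x+P)=-\kappa(a+b-x)\qquad(a<x<b).
\end{equation}
Write $\Gamma_{v_i}=[t_{i-1},t_i]$ and $t_i'=t_{i-3}+P$. By \eqref{six}, $\Gamma_{v_i-v_{i-1}}=[t_i,t'_{i+1}]$. Thus $v_i$ is a fault edge if and only if $t_{i+1}\ne t'_{i+1}$, and this holds if and only if $v_{i+3}$ is a fault edge. Shifting indices by three, we also see that all four intervals from $t_i$ or $t'_i$ to $t_{i+1}$ or $t'_{i+1}$ are contact arcs.

Suppose that $v_{i-1}$ and $v_i$ are both fault edges, and call these four points $a<a'<b<b'$. Starting from $\kappa(a')=1$, apply \eqref{pal} to $[a,b]$, $[a,b']$ and $[a',b']$ in turn. This gives
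\[
\kappa(a+b-a'+P)=-1,\qquad \kappa(a'+b'-b)=1,\qquad \kappa(b+P)=-1,
\]
and the last equality is false. So if $v_i$ is a fault edge, then $v_{i+1}$ and $v_{i+2}$ are not, whence $v_{i+3}=-v_i$. Fault edges therefore form complete straight lines which do not cross.

\step4 Let $(0,e,v)$ and $(0,e,v')$ be positively oriented triangles of two tilings. Let $U$ be the part of the plane above the row $S=T+\Z e$. By (i),
\[
(S\cup U)+v=U=(S\cup U)+v',
\]
so $v-v'$ preserves $S$. In particular, a family is determined by one of its rows of molecules.

Suppose that $A$ contains $(0,e,v)$ and has no fault edge transversal to $e$. Completing parallelograms gives the rows $\Z e$ and $v+\Z e$. By induction $A=\bigcup_j(a_j+\Z e)$, where $a_{j+1}-a_j-v$ preserves $S$. Between two consecutive rows the triangles are those of a lattice tiling. This gives (ii) and the first part of (iii). Finally, two parallel edges at a vertex are equal or opposite, so parallel families with a common tiling have a common row.
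\end{proof}

\subsection{Hypotheses}
We assume that there is at least one sliding family. For a family as above, $T$ meets each line $x+\Z u$ in either $0$ or $k$ sites. Let $m$ be the least value of $n/k$ over all families. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] (\emph{rows do not interlock}) For each family, the sites of $T$ on each line $x+\Z u$ are consecutive.
\item[(H2)] (\emph{shapes do not mix}) A packing which contains two different shapes has more than $m$ vacancies.
\end{itemize}
The second is void if there is only one shape. The first holds if $T$ is \emph{lattice-convex}, that is, if $T=\operatorname{conv}(T)\cap\Z^2$.

By (H1), $T$ is the disjoint union of the sets $B_q+iu$, $0\le i<k$, for some $B_q$ with $n/k$ sites. The \emph{blocks} $B_q+a+iu+jv$ partition $\Z^2$. We denote them by $(i,j)$, and call $i$ the column and $j$ the row. A \emph{gap} is a vacant block. A family is \emph{dominant} if $\#B_q=m$ and $J\Per(B_q)$ is minimal among the families with $\#B_q=m$.

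Fix a linear form $\ell$ which is injective on $\Z^2$, and order the sites by its values. The first site of a finite set is its \emph{head}. We translate each $T$ so that its head is $0$. We orient each $u$ so that $\ell(u)>0$, and call this direction \emph{downstream}.

In a packing, the block $(i,j)$ is a \emph{$q$-fault} if the blocks $(i',j')$ with $|i'-i|\le r_0$ and $|j'-j|\le1$ are covered by molecules of $q$ whose offsets satisfy $\sigma_{j-1}-2\sigma_j+\sigma_{j+1}\ne0$. Here $r_0$ is so large that these molecules include the two triangles of a fault edge.

\subsection{The cheapest defects}
The following lemma concerns defects which are not announced by the molecules before them. Its first step uses annihilating polynomials, as in \cite{KS}.

\begin{lemma}\label{defect}
Let a packing $\omega$ and a tiling $A$ have the same molecules with head in $\{\ell<0\}$. Suppose that the set $V$ of vacancies of $\omega$ satisfies $1\le\#V\le m$. Then $\#V=m$, and one of the following holds:
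\begin{itemize}
\item[(a)] $\omega$ consists of molecules of one family, and $V$ is a gap of that family;
\item[(b)] $\omega$ has faults of two non-parallel families arbitrarily far from $V$.
\end{itemize}
\end{lemma}

\begin{proof}
\step1 By (H2) there is only one shape $T$. We identify packings with their sets of heads, and functions on $\Z^2$ with formal series. Then $G=1_A-1_\omega$ vanishes on $\{\ell<0\}$, and $G\cdot1_T=1_V$.

Consider the finitely many vectors by which two copies of $T$ can touch. For each of their directions choose $h\in n\Z^2$, with $\ell(h)>0$, which is a multiple of all such vectors in that direction. By Lemma \ref{tilings}, a tiling with no fault transversal to $h$ is $h$-invariant. Hence $\prod_h(1-X^h)$ annihilates every tiling.

By compactness, on balls of fixed radius far from $V$ the packing $\omega$ agrees with tilings. So $G\prod_h(1-X^h)$ has finite support. Let $\mathcal H$ be a minimal set of vectors $h$ with this property. It is not empty, since otherwise $n$ would divide $\#V$. The series $G$ is a Laurent polynomial times $\prod_{h\in\mathcal H}\sum_{t\ge0}X^{th}$.

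\step2 Let $h$ span an extreme ray of the cone generated by $\mathcal H$. Let $\varphi\neq0$ be an integer linear form which vanishes at $h$ and is positive on the rest of $\mathcal H$. Then $\varphi$ is bounded below on the support of $G$. Some level set of $\varphi$ meets this support in an infinite set, since otherwise $h$ could be removed from $\mathcal H$.

Translate by $-th$ and let $t\to\infty$ along a subsequence. From $A$ and $\omega$ we obtain two distinct tilings $A',\omega'$ which agree on a half-plane $\{\varphi<\mathrm{const}\}$. Neither has a fault transversal to $h$, since they would then share a transversal period and be equal. For the same reason they are not both lattice cosets. By Lemma \ref{tilings} they are $q$-tilings for one family $q$ parallel to $h$, with different offsets in some row $S+a$.

Consider one of the $n/k$ lines $x+\Z u$ which make up $S+a$. By (H1), both $A$ and $\omega$ cover it by intervals of $k$ sites. These intervals agree far upstream and disagree far downstream, so the line contains a vacancy. Hence $\#V\ge n/k\ge m$. Equality holds, and $V$ has exactly one site on each line of $S+a$.

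\step3 One of $A',\omega'$ has a fault. Otherwise both would be lattice cosets. A line of faults of $A$ enters $\{\ell<0\}$, where $A=\omega$. Therefore $\omega$ has faults arbitrarily far from $V$ in each extreme direction of $\mathcal H$, and in the direction of the faults of $A$, if there are any.

Suppose that (b) fails. Then $\mathcal H=\{h\}$ and $A$ has no fault transversal to $h$, so $A=A'$ is a $q$-tiling. The series $G$ is supported on finitely many levels of $\varphi$. Our series have no zero divisors, since each has a first term. As $V$ and $T+a$ occupy the same levels, a comparison of the lowest and highest levels in $G\cdot 1_T=1_V$ shows that $G$ is supported on the level of $a$.

Thus $\omega$ agrees with $A$ outside $S+a$. A molecule $T+x\subset S+a$ satisfies $S+x=S+a$, and so belongs to $q$. This is (a).
\end{proof}

We shall use local versions of these lemmas. Call $y$ a \emph{$q$-site} if all molecules within distance $R$ of $y$ belong to $q$. By compactness and Lemma \ref{tilings}, we can fix $r\gg R\gg r_0$ so that the following hold whenever there is no vacancy within distance $r$ of $y$.
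\begin{itemize}
\item[(L1)] If there is a $q$-fault within distance $R/2$ of $y$, the next blocks upstream and downstream are $q$-faults too. Moreover $y$ is a $q$-site, and is a $q'$-site for no other $q'$.
\item[(L2)] $y$ is not a site of two distinct parallel families.
\item[(L3)] If $y$ is a $q$-site with no fault transversal to $q$ within distance $r$, its neighbours are $q$-sites.
\end{itemize}
By (L1), away from vacancies the faults form straight lines which neither end nor cross.

The pairs $(A,\omega)$ in Lemma \ref{defect} with $0\in V$ form a compact set on which $\#V$ is constant. Hence $V$ lies in a fixed ball, of radius $R_0$. Fix $R'\gg r_1\gg r+R_0$. A site $x$ is \emph{smooth} if the packing agrees with some tiling on the molecules whose heads precede $x$ and lie within distance $R_1$ of $x$. By compactness again, we can fix $R_2\gg R_1\gg R'$ so that the following hold.
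\begin{itemize}
\item[(L4)] Let $x$ be a smooth vacancy with at most $m$ vacancies within distance $R_1$. Then there are exactly $m$, all within distance $R_0$. Either (a) they form a gap of a family $q$, and all sites within distance $R'$ of $x$ are $q$-sites, or (b) there are two non-parallel faults at distance between $R'$ and $R_1$ from $x$.
\item[(L5)] A site with no vacancy within distance $R_2$ is smooth. If two shapes occur within distance $R_1$ of a site, there are more than $m$ vacancies within distance $R_2$.
\end{itemize}

\section{Mesoscopic description}\label{S2}
From now on $J$ is fixed and $\mu$ is large. Let $\varepsilon=e^{-\mu m-J\Per(B_q)}$ for a dominant $q$. Define $z\in(0,1)$ by $z^n+\varepsilon z^m=1$, and set $p=\varepsilon z^m$, which is of order $e^{-m\mu}$.

Multiplying all weights by $z$ per site does not change the Gibbs states. A molecule then has weight $1-p$, and a set $V$ of vacancies has weight
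\begin{equation}\label{weight}
(ze^{-\mu-4J})^{\#V}e^{2J\adj(V)}\le(Cp^{1/m})^{\#V},
\end{equation}
where $\adj(V)$ counts the nearest-neighbour pairs in $V$. A gap of a dominant family has weight $p$. Any other gap has weight at most $(1-c)p$. We use the lengths
\[
w=\lfloor p^{-1/(10m^2)}\rfloor,\qquad s=Kw,\qquad W=K'w,\qquad L=\lceil w/p\rceil,
\]
where $K'\gg K\gg1$ are fixed integers.

\subsection{Good cells}
Let $q$ be dominant. A \emph{$q$-cell} is the union of the blocks $(i,j)$ with $aL\le i<(a+1)L$ and $bW\le j<(b+1)W$. It has $\alpha=mLW$ sites, and we identify it with $(a,b)\in\Z^2$. Distance, adjacency and connectedness of cells refer to the maximum norm.

For a set $X$ of cells, $|X|$ is their number, and $X^+$ is $X$ together with the adjacent cells. We call $X^+\setminus X$ the \emph{collar} of $X$. The set $\partial X$ consists of the cells of $X$ which share a side with a cell outside $X$.

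Assign \emph{marks} $\xi\in\{0,1\}$ to the heads of the blocks. A \emph{walker} in a row moves from column $i$ to $i+k$ if the mark there is $0$, laying a molecule. It moves to $i+1$ if the mark is $1$, leaving a gap. Its offset is its column modulo $k$. The marks of a cell are \emph{typical} if:
\begin{itemize}
\item[(T1)] they vanish in the first and last $W$ columns;
\item[(T2)] in each row, the walkers started in the first $k$ columns all arrive at the same block on leaving the cell;
\item[(T3)] in each of the $K'$ groups of $w$ consecutive rows, the exit offsets do not form an arithmetic progression modulo $k$.
\end{itemize}
For independent marks equal to $1$ with probability $p$, let $\pi$ be the probability of being typical. Let $\nu$ be the conditional law of the \emph{exit state}, that is, of the exit positions relative to the end of the cell.

\begin{lemma}\label{typical}
After $t\ge2k$ columns, the offset of a walker takes any given value with probability at most $1-c\min(1,pt)$. Moreover $\pi\ge1-1/w$.
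\end{lemma}

\begin{proof}
In the last $\min(t,\lfloor1/p\rfloor)$ columns the walker meets no mark $1$ with probability at least $c$, and exactly one with probability at least $c\min(1,pt)$. This proves the first claim, which shows that (T2) holds and (T3) fails with probability at most $Ce^{-cw}$.

With probability at least $c$, a stretch of $\lfloor 1/p\rfloor$ blocks carries exactly $k-1$ well separated marks $1$, in columns congruent to $0,1,\dots,k-2$ in this order. These marks merge all walkers. So (T2) fails with probability at most $We^{-cw}$. Finally, (T1) fails with probability at most $2pW^2$.
\end{proof}

To a packing we attach independent auxiliary variables. Each site carries $\eta\in\{0,1\}$, equal to $1$ with probability $p$. Each pair of neighbouring vacancies is \emph{closed} with probability $e^{-2J}$.

\begin{definition}[good cell]
A $q$-cell is \emph{good} if:
\begin{itemize}
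\item[(G1)] all molecules meeting it belong to $q$;
\item[(G2)] the marks equal to $0$ at heads of molecules, to $1$ at heads of gaps, and to $\eta$ elsewhere are typical;
\item[(G3)] every pair joining one of its gaps to a vacancy outside that gap is closed.
\end{itemize}
Otherwise it is \emph{bad}.
\end{definition}

A \emph{configuration} in a finite set $X$ of $q$-cells consists of two things. The first is an entry state for each cell whose upstream neighbour is outside $X$. This prescribes the molecules of $q$ entering that cell, and has weight $\nu$. The second is a compatible packing by molecules with head in $X$, each contained in $X$ or belonging to $q$. These molecules and the vacancies in $X$ have the weights given above. We denote by $Z_q(X;F)$ the weighted sum of $F$, averaged over the auxiliary variables, and set $Z_q(X)=Z_q(X;1)$.

\begin{lemma}\label{factor}
If $X'\subset X$ and $F$ depends only on the configuration and the auxiliary variables in $X\setminus X'$, then
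\[
Z_q(X;F\,1_{\{X'\text{ good}\}})=\pi^{|X'|}Z_q(X\setminus X';F).
\]
Moreover, the weights factorize over the connected components of a set of cells.
\end{lemma}

\begin{proof}
Condition (G3) cancels the interaction of the gaps of a good cell with all other vacancies. Given the entry state, each assignment of marks corresponds to exactly one packing of the cell satisfying (G1), and its weight is the probability of the marks. By (T2), summing over typical marks gives $\pi$ times the law $\nu$ of the exit state, whatever the entry state is. No molecule or pair of neighbours joins two non-adjacent cells.
\end{proof}

\subsection{Tubes}
A \emph{region} is a finite set $D\subset\Z^2$ whose complement is a union of sets $O_q$, with $q$ dominant. Here $O_q$ is a union of $q$-cells, and the sets $O_q^+$ are pairwise disjoint. Configurations in $D$ are defined as above, with an entry state for each $q$-cell which follows a cell of $O_q$. We impose (G1) and (G2) on the collars of the $O_q$, and write $\langle F\rangle_D$ for the weighted sum of $F$.

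Vacancies, and the blocks in the definition of a fault, are taken in $D$. In the definition of smoothness we compare only molecules meeting $D$. Sites within distance $R$ of $O_q$ count as $q$-sites only. Within distance $cW\gg s$ of $O_q$, all molecules belong to $q$. Hence (L1)--(L5) remain true there, with alternative (a) in (L4), except that a line of faults stops where its defining blocks would leave $D$.

A \emph{cluster} is a component of the set of vacancies, two of them being joined if their distance is at most $s$. It is \emph{simple} if it has at most $m$ sites and its head is smooth.

For any family $q$, dominant or not, a \emph{tube} is the union of the rows $bw\le j<(b+1)w$. Its \emph{sections} are its columns. A section is \emph{clear} if no block within $r_1$ rows and columns of it contains a vacancy. A clear section is \emph{active} if it contains a $q$-fault, or if the tube meets $O_q$ within $w$ columns of it.

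Consecutive clear sections are both active or both inactive. This follows from (L1), except near the end of a cell where the tube, or the next one, enters or leaves $O_q$. There the tube is active by (T1), (T3) and the definition of $\nu$.

Each maximal run of non-clear sections is due to a single cluster. That cluster causes a \emph{birth} if the tube is inactive just upstream of the run and active just downstream. It causes a \emph{death} in the opposite case. A tube has the same activity at its two ends at infinity, so
\begin{equation}\label{balance}
\#\text{births}=\#\text{deaths}.
\end{equation}
A cluster is \emph{regular} if it is simple and causes no birth or death. All other clusters, and their sites, are \emph{exceptional}.

\begin{lemma}\label{cross}
Let two non-parallel tubes pass within distance $w$ of $y$. Suppose that all vacancies within distance $s/3$ of $y$ belong to simple clusters. Then the tubes are not both active at all their clear sections within distance $s/4$ of $y$.
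\end{lemma}

\begin{proof}
Near $O_q$ only $q$-tubes are active, so we may suppose that $y$ is at distance at least $s$ from the complement of $D$. The ball of radius $s/3$ meets at most one cluster. If it meets none, two lines of faults would cross, against (L1).

Otherwise let $x$ be the head of the cluster. Take a line of faults in each tube, upstream of the cluster. Since $x$ is smooth and a tiling has faults in only one direction, these lines do not both pass within distance $R'$ of $x$. So one of them runs through the ball at distance more than $R'$ from $x$. The other tube contains either a line of faults running through the ball, or two half-lines ending near $x$, one upstream and one downstream. In either case two lines of faults cross away from the cluster, against (L1).
\end{proof}

\begin{lemma}\label{spread}
{\rm(i)} A regular cluster is a gap of some family $q$. A $q$-tube passing within bounded distance of it is active on both sides, and all sites within distance $w$ of it are $q$-sites.

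{\rm(ii)} There is $C_1$, independent of $K$, with the following property. Suppose that a $q$-tube has an active section within distance $\rho\ge w$ of $y$, and that there is no exceptional vacancy within distance $C_1\rho+s/2$ of $y$. Then $y$ is a $q$-site.
\end{lemma}

\begin{proof}
For a regular cluster, alternative (b) of (L4) would give two non-parallel tubes which are active on one side of it, and hence on both. Lemma \ref{cross} excludes this, so (a) holds. The gap changes one offset by $1$, so there is a $q$-fault just upstream or just downstream. This proves (i) with $R'$ in place of $w$.

In (ii) there are no births or deaths near $y$. By Lemma \ref{cross}, no tube transversal to $q$ is active near a segment joining $y$ to the active section. Hence near this segment there is no transversal fault at distance more than $r$ from the vacancies, no regular gap of a transversal family, and no transversal $O_{q'}$.

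Start from a $q$-site of the active section and move towards $y$. At distance at least $2r$ from the vacancies, (L3) keeps us on $q$-sites. When we approach a regular gap of a family $q'$, or the set $O_{q'}$, we first reach $q'$-sites. Then $q'=q$ by (L2), and we can continue. This proves (ii). Applying it with $\rho=2w$ completes (i).
\end{proof}

\section{Asymptotic analysis}\label{S3}
We can now state the main result.

\begin{theorem}[columnar phases]\label{main}
Suppose that $\T$ has a sliding family and satisfies {\rm(H1)} and {\rm(H2)}, and let $J\ge0$. For every sufficiently large $\mu$ there are a non-empty set $\mathcal S$ of dominant families and distinct Gibbs states $\P_q$, $q\in\mathcal S$, with the following properties.
\begin{itemize}
\item[(i)] For each finite $F\subset\Z^2$, the law under $\P_q$ of the molecules meeting $F$ is within $C_Fe^{-c\mu}$, in total variation, of their law in a $q$-tiling with independent uniform offsets.
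\item[(ii)] The periodic Gibbs states are exactly the convex combinations of the $\P_q$.
\item[(iii)] Every isometry $g$ of $\Z^2$ which maps molecules to molecules preserves $\mathcal S$, and maps $\P_q$ to $\P_{gq}$. In particular, the group of translations preserving $\P_q$ is $\Lambda_q$, which has index $m$ and contains the sliding step $u$.
\end{itemize}
\end{theorem}

\subsection{The cost of a transition region}
For a configuration in a region $D$, define marks on all of $D$ as follows: $\xi=0$ at heads of molecules, $\xi=1$ at heads of regular clusters, and $\xi=\eta$ elsewhere. We consider three quantities:
\begin{itemize}
\item $E$, the number of exceptional vacancies;
\item $N$, the number of cells of dominant families which are contained in $D$ and whose marks $\xi$ are not typical;
\item $I$, the number of heads of molecules in $D$ at distance more than $s$ from all active sections of dominant families.
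\end{itemize}

\begin{proposition}\label{key}
There is $\gamma>0$ such that, for $\mu$ large and every region $D$,
\[
\big\langle w^{\gamma(E+N)}e^{\gamma pI}\big\rangle_D\le e^{\#D/\alpha}.
\]
\end{proposition}

\begin{proof}
\step{1: births are paid for by deaths} Let $E_2$ be the number of simple exceptional clusters which cause no death. Let $E_1$ be the number of sites in the other exceptional clusters, so that $E=E_1+mE_2$. A cluster $V$ causes at most $C_0\#V$ deaths, for some $C_0\ge1$. By \eqref{balance}, $E_2\le C_0E_1$.

Put $\beta=1/(4mC_0)$. Multiply the weight of each site counted by $E_1$ by $w^{1/(2m)}$, and that of each cluster counted by $E_2$ by $w^{-\beta}$. The weight of the configuration is then multiplied by
\begin{equation}\label{tilt}
\Psi=w^{E_1/(2m)-\beta E_2}\ge w^{E_1/(4m)}\ge w^{cE}.
\end{equation}
In the rest of the proof we use these modified weights.

\step{2: exploration} Fix the entry states, whose weights add up to $1$. We reveal the configuration as follows. Let $x$ be the first site of $D$ which is not yet known to be covered or vacant.

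If $x$ is vacant, it is the head of a cluster. We reveal this cluster, and whether it is regular or counted by $E_1$ or by $E_2$. If $x$ is covered, it is the head of a molecule, which we reveal. If a different shape has already been revealed within distance $R_1$, we also reveal the cluster with more than $m$ sites given by (L5), unless it is already known.

The possible histories form a tree. We call its internal vertices \emph{nodes}, and denote them by the current site $x$. The \emph{past} of a node is what has been revealed before it. Its \emph{options} are the possible next revelations, each with the weight of the objects revealed. If $\Sigma_x$ is the total weight of the options at $x$, then by induction on the tree
\begin{equation}\label{kraft}
\sum_{\text{histories}}\text{weight}\cdot\prod_x\Sigma_x^{-1}\le1 .
\end{equation}
We now fix a configuration and bound $\prod_x\Sigma_x$ along its history.

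\step{3: the options at a node} At most $(Cs^2)^t$ clusters of $t$ sites contain a given site. By \eqref{weight} and the choice of $w$, we always have $\Sigma_x\le C$. The options involving a cluster of more than $m$ sites have total weight at most
\[
C\sum_{t>m}(Cw^3p^{1/m})^t\le pw^{-3}.
\]
We use $\Sigma_x\le C$ at the nodes within distance $R_2$ of an exceptional vacancy. There are at most $CE$ of these.

Let $x$ be any other node. If $x$ is not smooth, there is a regular gap within distance $R_2$. This gap has already been revealed, for otherwise Lemma \ref{spread}(i) would make $x$ smooth. So in that case no cluster can start at $x$. It follows that every option at $x$ is of one of four kinds: a molecule of the prevailing shape, an option with a cluster of more than $m$ sites, a regular gap, or a simple exceptional cluster.

Suppose that a regular gap of a family $q$ is an option. By Lemma \ref{spread}(i), a $q$-tube passing near $x$ has an active section at distance about $s/4$ upstream. Since $K$ is large, this fact is determined by the past. So if $q$ is dominant, $x$ is not counted by $I$.

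Moreover, no regular gap of another family $q'$ is an option. If $q'$ is transversal to $q$, a configuration realizing that option would contradict Lemma \ref{cross}. If $q'$ is parallel to $q$, the past would contradict (L2).

Let $b_x$ be the total weight of the simple exceptional options. We have shown that
\begin{equation}\label{node}
\Sigma_x\le1-cp\,1_{\{x\text{ is counted by }I\}}+pw^{-3}+b_x .
\end{equation}

\step{4: where births and deaths are possible} Call a node \emph{poor} if $b_x>0$. Divide the plane into squares of side $w$, and let $Q$ be the number of squares containing a poor node. We claim that
\begin{equation}\label{bx}
\sum_xb_x\le Cp\,w^{2-\beta}Q .
\end{equation}
By (L4), there are boundedly many simple options at a node. Those without a death contribute at most $Cpw^{-\beta}$ per node. Those with a death contribute at most $Cpw^{1/2}$, and it suffices to show that they occur at no more than $Cw$ nodes of a square.

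Take a tube near the square, and its section at distance $s/4$ upstream. This section is in the past of all nodes of the square. If a simple cluster at $x$ causes a death in the tube, the section contains a fault, and all its lines of faults end within bounded distance of $x$. So $x$ lies within bounded distance of one fixed line. This proves \eqref{bx}.

Next let $x$ be poor, and suppose that all sites within distance $2s$ of $x$ are $q$-sites. Consider the $q$-tube through $x$ and its two neighbours, and their sections at distance $s/4$ upstream. These are in the past and are clear. We claim that for a suitable constant $C_2$,
\begin{equation}\label{flat}
\text{one of these sections lies in $D$ and has at most $C_2$ faults.}
\end{equation}
Suppose not, and take any configuration with the same past and a simple cluster $V$ at $x$. All but boundedly many of these lines of faults run past $V$ at distance more than $R'$, so the three tubes stay active.

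No other family has an active section near $V$. This is clear if $x$ is within distance $s$ of $O_q$. Otherwise $V$ lies between two lines of $q$-faults. A transversal line of faults near $V$ would extend until it crossed one of them, so there is none. Hence (L4)(a) holds for a family parallel to $q$, which is $q$ by (L2). A line of faults of another parallel family, followed upstream, would reach $q$-sites in the past or near $V$, against (L1).

Thus $V$ is regular. So $x$ is not poor, and this contradiction proves \eqref{flat}.

\step{5: counting poor squares} Call a vector of $w$ offsets \emph{nearly flat} if it has at most $C_2$ non-zero second differences. There are at most $w^C$ such vectors. Let $L_0=\lceil w^{\beta/2-1}/p\rceil$.

Consider a stretch of a dominant tube which is contained in $D$ and has between $L_0$ and $L$ columns. Call it \emph{returning} if the walkers driven by $\xi$ along it carry some nearly flat vector to a nearly flat vector. For independent marks, Lemma \ref{typical} bounds the probability of this by
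\begin{equation}\label{return}
w^C(1-cpL_0)^w\le\exp(-cw^{\beta/2}).
\end{equation}
Let $Y=Y(\xi)$ be the sum, over all dominant tubes, of the largest number of disjoint returning stretches. We claim that
\begin{equation}\label{Q}
w^2Q\le CI+CwL_0\,(E+Y+\#D/\alpha).
\end{equation}

Let $C_3$ be a large constant. At most $CE$ squares are within distance $2C_3s$ of an exceptional vacancy. Among the other squares counted by $Q$, consider those at distance more than $2s$ from all dominant active sections. Each has at least $cw^2$ heads counted by $I$ within distance $w$, so there are at most $CI/w^2$ of them.

Each remaining square is near an active section of a dominant family $q$. By Lemma \ref{spread}(ii) and \eqref{flat}, there is a clear, nearly flat section of a $q$-tube within distance $s$ of it. We select one such section.

Cut the dominant tubes at the ends of the cells, delete the sections within distance $C_3s$ of an exceptional vacancy, and keep the pieces which contain a selected section. Along such a piece the nearby active tube has no death, so the piece consists of $q$-sites by Lemma \ref{spread}(ii). It therefore lies in $D$, and its molecules are laid by the walkers driven by $\xi$. Each piece either has $L$ columns or ends near an exceptional vacancy. Hence there are at most $C(E+\#D/\alpha)$ pieces.

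If a piece contains at most $y$ disjoint returning stretches, its selected sections are covered by $y+1$ intervals of $L_0$ columns. Each interval accounts for at most $CL_0/w$ squares. This proves \eqref{Q}.

\step{6: conclusion} By \eqref{node}, \eqref{bx} and \eqref{Q}, and since $p\alpha\le Cw^2$,
\[
\prod_x\Sigma_x\le e^{\mathcal R-cpI},\qquad
\mathcal R=CE+Cw^{-\beta/2}\big(pI+Y+\#D/\alpha\big).
\]
So \eqref{kraft} gives
\begin{equation}\label{first}
\langle\Psi e^{-\mathcal R+cpI}\rangle_D\le1 .
\end{equation}

We apply \eqref{kraft} a second time, now with $\xi$ fixed and its probability under independent marks factored out. A molecule with head $x$ then has weight $1_{\{\xi_x=0\}}$, and a regular gap has weight at most $1_{\{\xi_x=1\}}$. Exceptional clusters keep their weights. Thus \eqref{node} holds without its negative term, and with $2pw^{-3}$ in place of $pw^{-3}$. For every $g\ge0$ we get
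\begin{equation}\label{second}
\langle\Psi e^{-\mathcal R}g(\xi)\rangle_D\le\mathbb E\,g,
\end{equation}
where $\mathbb E$ refers to independent marks.

Take $g=e^{2Y}w^{2\gamma N}$. For one family, distinct cells are independent, and so are disjoint stretches. There are at most $CL\,\#D$ stretches, and $\alpha L\le w^C$. We use H\"older's inequality over the finitely many families, Lemma \ref{typical} and \eqref{return}. If $\gamma$ is small, they give $\mathbb Eg\le e^{\#D/\alpha}$. The Cauchy--Schwarz inequality, applied to \eqref{first} and \eqref{second}, now yields
\[
\big\langle\Psi e^{-\mathcal R+cpI/2+Y}w^{\gamma N}\big\rangle_D\le e^{\#D/(2\alpha)}.
\]
By \eqref{tilt}, this implies the proposition for $\gamma$ small and $\mu$ large.
\end{proof}

\subsection{Contours}
A finite set of $q$-cells is \emph{full} if its complement is connected through sides. A \emph{contour} is a connected full set. We first decompose the inside of a contour into a transition region and \emph{islands} occupied by the various phases.

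\begin{lemma}\label{islands}
There is $\gamma_1>0$ such that the following holds for $\mu$ large. Let $\Delta$ be a contour of a dominant family. To every configuration in $\Delta^+$ in which the collar is good and all cells of $\partial\Delta$ are bad, one can associate disjoint contours $H_i$ of dominant families $q_i$ with these properties.
\begin{itemize}
\item[(i)] $H_i^+\subset\Delta$, the cells of $(\partial H_i)^+$ are good, and $D=\Delta^+\setminus\bigcup H_i$ is a region containing the collars of the $H_i$.
\item[(ii)] The configuration in $D$ belongs to an event $\mathcal E_D$, depending only on $\Delta$ and the $H_i$, such that
\[
\langle1_{\mathcal E_D}\rangle_D\le w^{-\gamma_1t}e^{-3\#D/\alpha},\qquad t=|\partial\Delta|+\sum_i|\partial H_i|.
\]
\item[(iii)] The sum of $e^{-\#D/\alpha}\prod_iw^{-\gamma_1|\partial H_i|/2}$ over all possible collections $\{H_i\}$ is at most $1$.
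\end{itemize}
\end{lemma}

\begin{proof}
\step1 Regard $\Delta^+$ as a region. A cell of a dominant family is \emph{calm} if all cells of that family within distance $2$ lie in $\Delta^+$, are good, and contain no exceptional vacancy.

If $x$ is a calm $q$-cell, no good cell of another family meets $\{x\}^+$. Indeed, by (T3) and the absence of deaths, all clear $q$-sections within half a cell of $\{x\}^+$ contain faults. A cell of another family which meets $\{x\}^+$ contains a disc of radius $cW$ in that zone. Since $K'$ is large, this disc contains a $q$-fault far from the vacancies. By (L1), that cell violates (G1).

Take the connected components of calm cells of each family, and fill their holes. By the last paragraph, any two of the resulting contours are nested, or each misses the other and its collar. In the second case their collars are disjoint if their families differ. Each of them lies, with its collar, in $\Delta$. Discard those with $|\partial H|<n_0$, where the constant $n_0$ is fixed in Step 3. Let the $H_i$ be the maximal ones among the rest. Then (i) holds.

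\step2 We now work in the region $D$. Call \emph{flaws} the objects counted by $E$ and $N$. Whether a vacancy is exceptional depends only on the configuration within distance $2s$. So a vacancy of $D$ which is exceptional in $\Delta^+$ is also exceptional in $D$.

Let $x$ be a $q$-cell such that $\{x\}^+$ contains an active $q$-section. Suppose that there is no exceptional vacancy and no atypical $q$-cell of $D$ within a large constant distance of $x$, measured in $q$-cells. The active tube then stays active along this neighbourhood. By Lemma \ref{spread}(ii) with $\rho=CW$, all cells within distance $2$ of $x$ consist of $q$-sites. Each of them therefore lies in $O_q$ or in $D$. In the second case its gaps are regular and its marks are typical, so it is good.

A good cell contains active sections. Hence every cell of $\partial\Delta$, being bad, is within bounded distance of a flaw. The same is true of every non-calm cell $x$ outside $O_q$ such that $\{x\}^+$ contains an active section. For otherwise, by the last paragraph, some cell within distance $2$ of $x$ would lie in $O_q$ and prevent $x$ from being calm. It cannot lie in an island, since it would be within distance $2$ of a calm cell. So it lies outside $\Delta^+$, and $x$ is near $\partial\Delta$, hence near a flaw.

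Applying this to the collars of the $H_i$ gives
\begin{equation}\label{e1}
t\le C(E+N),
\end{equation}
with $C$ independent of $n_0$.

A head not counted by $I$ lies in a dominant cell $x$ with an active section in $\{x\}^+$. If $x$ is calm, its component has been discarded, so $x$ is within distance $n_0$ of a non-calm cell adjacent to that component. In every case $x$ is within distance $n_0+C$ of a flaw. Since regular gaps are isolated, $\#D$ is at most $C$ times the number of heads plus $CE$. Hence
\begin{equation}\label{e2}
\#D\le C\alpha n_0^2(E+N)+CI .
\end{equation}

Let $\mathcal E_D$ be the event that \eqref{e1} and \eqref{e2} hold. We have $p\alpha\ge w^2$. So on this event, for $\mu$ large,
\[
\gamma(E+N)\log w+\gamma pI\ge\gamma_1t\log w+4\#D/\alpha,
\]
with $\gamma_1>0$ independent of $n_0$. Proposition \ref{key} gives (ii).

\step3 Scan the sites of $\Delta^+$ in order. Each site not yet accounted for either belongs to $D$ or is the head of an island. There are at most $C^j$ islands with a given head and $|\partial H|=j$. As in \eqref{kraft}, (iii) follows from
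\[
e^{-1/\alpha}+\sum_{j\ge n_0}(Cw^{-\gamma_1/2})^j\le1 .
\]
Since $\alpha\le w^C$, this holds for a large constant $n_0$ and $\mu$ large.
\end{proof}

We recall what we need from the cluster expansion \cite{KP}. Let $\tau$ be large, and let $\Phi$ be a translation-invariant weight on contours with $0\le\Phi(\Delta)\le e^{-\tau|\partial\Delta|}$. Let $\Xi_\Phi(X)$ be the sum of $\prod\Phi(\Delta)$ over the collections of contours whose boundaries lie in $X$ and are at mutual distance at least $2$. Then there is a number $g_\Phi$ such that
\begin{equation}\label{KP}
0\le g_\Phi\le\sum_{\partial\Delta\ni0}\Phi(\Delta),\qquad
\big|\log\Xi_\Phi(X)-g_\Phi|X|\big|\le|\partial X|
\end{equation}
for every finite $X$. A contour occurs with probability at most $\Phi(\Delta)$. As $X$ exhausts $\Z^2$, the law of the collection converges, uniformly in the shape of $X$, to a translation-invariant mixing law.

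Let $\Delta^\circ=\Delta\setminus(\partial\Delta)^+$, which is full. For $q$ dominant define
\[
Z_q^*(\Delta;F)=Z_q(\Delta;F\,1_{\{\partial\Delta\text{ bad}\}}),\qquad
\Phi_q(\Delta)=\frac{Z_q^*(\Delta;1)}{\pi^{|\Delta\setminus\Delta^\circ|}Z_q(\Delta^\circ)} .
\]
The \emph{external contours} of a configuration are the maximal sets obtained by filling the components of bad cells. By Lemma \ref{factor} and iteration, $Z_q(X)=\pi^{|X|}\Xi_{\Phi_q}(X)$ for full $X$. Following \cite{Z}, set
\[
\tau=\tfrac16\gamma_1\log w,\quad \Phi_q'(\Delta)=\min\big(\Phi_q(\Delta),e^{-\tau|\partial\Delta|}\big),\quad
f_q=\log\pi+g_{\Phi'_q},\quad f=\max_qf_q .
\]
Then $|f_q|\le1$. Let $\mathcal S$ be the set of dominant families with $f_q=f$.

To classify the Gibbs states we carry one more quantity through the estimates. A \emph{screen} is a contour $H$ of a family in $\mathcal S$ such that all cells of $(\partial H)^+$ are good. Fix an integer $d\ge2$. A site is \emph{screened} if it lies in a cell of some screen $H$, at distance more than $d$ from $\partial H$. For a configuration in $X$, let $\alpha U$ be the number of sites of $X$ which are not screened by screens with $H^+\subset X$. Choose $\delta>0$ with $\delta\le(2d+1)^{-2}$, and $\delta\le(f-f_q)/2$ for all dominant $q\notin\mathcal S$.

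\begin{proposition}\label{PS}
For $\mu$ large, independently of $d$, and for all full sets $X$ and contours $\Delta$ of a dominant family $q$,
\begin{align}
Z_q^*(\Delta;e^{\delta U})&\le e^{f|\Delta|-3\tau|\partial\Delta|},\label{a}\\
Z_q(X)&\le e^{f|X|+|\partial X|}&&\text{if }q\in\mathcal S,\label{b}\\
Z_q(X;e^{\delta U})&\le e^{f|X|+2|\partial X|}&&\text{if }q\notin\mathcal S.\label{c}
\end{align}
Moreover $\Phi_q=\Phi_q'$ for $q\in\mathcal S$.
\end{proposition}

\begin{proof}
We argue by induction on the number of cells.

\step1 We deduce \eqref{a} from \eqref{b} and \eqref{c} for smaller sets. By Lemma \ref{factor} we may add a good collar to $\Delta$, at the price of a factor $e^{C|\partial\Delta|}$. Fix the islands of Lemma \ref{islands}, and let $X_i=H_i\setminus\partial H_i$. These sets are full and smaller than $\Delta$.

The cells of $\partial H_i$ are good. So, as in Lemma \ref{factor}, the configurations in $D$ and in the $X_i$ decouple, and all their entry states have law $\nu$. Moreover
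\[
U\le\#D/\alpha+(2d+1)^2\sum_i|\partial H_i|+\sum_{q_i\notin\mathcal S}U(X_i).
\]
Drop all further conditions on the $X_i$. By induction, these islands contribute at most
\[
w^{-\gamma_1t}e^{-2\#D/\alpha}\prod_ie^{f|H_i|+C|\partial H_i|}
\le e^{f|\Delta|}\,(Cw^{-\gamma_1})^{t}\,e^{-\#D/\alpha},
\]
where we used $\sum_i|H_i|=|\Delta^+|-\#D/\alpha$. Lemma \ref{islands}(iii) gives \eqref{a}.

\step2 The rest is the argument of \cite{Z,BI}. Put $a=f-f_q$. From \eqref{a} and \eqref{KP} we get $\Phi_q(\Delta)\le e^{a|\Delta|-2\tau|\partial\Delta|}$. So $\Phi_q(\Delta)=\Phi'_q(\Delta)$ unless $a|\Delta|>1$, in which case we call $\Delta$ \emph{large}. If $q\in\mathcal S$ there are no large contours, and \eqref{b} follows from \eqref{KP}.

Let $q\notin\mathcal S$. Sum over the large external contours $\Delta_i$, and let $X_0=X\setminus\bigcup\Delta_i$. We have $U\le|X_0|+\sum_iU(\Delta_i)$, and the configurations in $X_0$ contribute at most $\pi^{|X_0|}\Xi_{\Phi_q'}(X_0)$. By \eqref{a} and \eqref{KP},
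\[
Z_q(X;e^{\delta U})\le e^{f|X|+|\partial X|}\sum_{\{\Delta_i\}}e^{-a|X_0|/2}\prod_ie^{-2\tau|\partial\Delta_i|}.
\]

Let $\Phi(\Delta)=e^{-\tau|\partial\Delta|}$ for large contours, and $\Phi(\Delta)=0$ otherwise. Since $|\Delta|\le|\partial\Delta|^2$,
\[
g_\Phi\le a\sum_{\partial\Delta\ni0}|\Delta|e^{-\tau|\partial\Delta|}\le a/2 .
\]
Also $e^{g_\Phi|\Delta|}\le e^{\tau|\partial\Delta|}\Xi_\Phi(\Delta^\circ)$ by \eqref{KP}. The sum over $\{\Delta_i\}$ is therefore at most
\[
e^{-g_\Phi|X|}\sum_{\{\Delta_i\}}\prod_i\Phi(\Delta_i)\Xi_\Phi(\Delta_i^\circ)=e^{-g_\Phi|X|}\Xi_\Phi(X)\le e^{|\partial X|}.
\]
This proves \eqref{c}.
\end{proof}

\subsection{Description of the Gibbs states}

\begin{proof}[Proof of Theorem \ref{main}]
\step{1: construction} Let $q\in\mathcal S$ and let $X$ be full. Under the normalized weights in $X$, the external contours have the same law as the outermost contours of the model $\Xi_{\Phi_q}$. The cluster expansion applies to this model by Proposition \ref{PS}.

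Given the external contours, the configuration can be sampled from independent pieces. There is one piece for each contour, together with the marks of the cells just upstream of it, and one for the marks of each remaining cell. The packing in a cell depends only on the pieces containing it and its upstream neighbour. Hence, as $X$ exhausts the plane, the measures converge, uniformly in the shape of $X$, to a Gibbs state $\P_q$. This state is invariant and mixing under the translations of the cells.

Fix $F$. With probability at least $1-Ce^{-\tau}$, no contour comes within three cells of $F$. In that case the marks in the cells near $F$ are within $C/w$, in total variation, of independent marks, and the molecules meeting $F$ are laid by walkers started a full cell upstream.

With probability at least $1-C_Fp$ there is no mark $1$ near $F$. Starting a walker one column later shifts the law of its final offset by $1$, up to an error $Cp$. By (T2), it also leaves this law unchanged up to an error $C/w$. So the offsets are independent and uniform up to an error $C_F/w$. This proves (i). The $\P_q$ are distinct, because $q$-faults occur only in $q$-tilings.

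\step{2: most sites are screened} Let $\P$ be any Gibbs state, and let $q\in\mathcal S$. Let $\Delta$ be a square of $M\times M$ $q$-cells. From a sample $\omega$ of $\P$, keep only the molecules contained in $\Delta\setminus\partial\Delta$, and add independent entry states. This gives a configuration $\hat\omega$ in $\Delta$ in which $\partial\Delta$ is bad.

Emptying a boundary layer of bounded width changes weights and partition functions by factors $e^{O(M)}$, where the constant may now depend on $\mu$. So the DLR condition bounds the probability of each $\hat\omega$ by $e^{O(M)}/Z_q(\Delta)$ times its weight. By \eqref{KP}, $Z_q(\Delta)\ge e^{f|\Delta|-O(M)}$. Then \eqref{a} shows that $e^{\delta U(\hat\omega)}$ has expectation $e^{O(M)}$. By Jensen's inequality, the expected number of unscreened sites of $\Delta$ is $O(M/\delta)$.

By (T1) and convexity, a good cell of $\hat\omega$ lies within bounded distance of $\Delta\setminus\partial\Delta$. A screen $H$ of $\hat\omega$ has a good collar, so it is far from the emptied layer. Thus the cells of $H\setminus H^\circ$ are good for $\omega$ as well, if we use the same auxiliary variables.

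\step{3: completeness} For each $q\in\mathcal S$ take a square of $q$-cells containing $\Delta$. Let $G_q$ consist of the cells outside this square, and of the bad cells of $\omega$ joined to them through bad cells. Let $X_q$ be the complement of $G_q^+$. It is full and has a good collar. By the DLR condition and Lemma \ref{factor}, given $G_q$ the configuration in $X_q$ is distributed according to the normalized weights. By Step 2, $X_q$ contains $H^\circ$ for every screen $H$ of $\hat\omega$ of the family $q$.

Suppose now that $\P$ is periodic. Let $\mathcal L$ be a lattice preserving $\P$ and all the decompositions into cells. For a local event $\mathcal A$ and $x\in\mathcal L\cap\Delta$, Step 1 gives
\[
\P(\mathcal A)=\P(\mathcal A+x)\le\P(x\text{ is not screened in }\hat\omega)+\sum_{q\in\mathcal S}\P_q(\mathcal A)+o(1),
\]
where $o(1)\to0$ as $d\to\infty$, uniformly in $M$ and $x$. Average over $x$, let $M\to\infty$, and then let $d\to\infty$. We obtain $\P\le\sum_{q\in\mathcal S}\P_q$. The $\P_q$ are ergodic under $\mathcal L$, so $\P$ is a convex combination of them. This proves (ii).

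\step{4: symmetry} The $\P_q$ are distinct and ergodic under a common lattice, hence mutually singular. They are therefore the extreme points of the set of periodic Gibbs states, and any isometry $g$ as in (iii) permutes them. By (i), the image of $\P_q$ can only be $\P_{gq}$.
\end{proof}

\section{Applications and remarks}\label{S4}
1. For convex tiles the theorem completes the answer to the question of whether there is a phase transition.

\begin{corollary}\label{convex}
Let $T$ be a lattice-convex polyomino which tiles $\Z^2$ by translations. If $T$ is a straight bar, the hard-core gas of its translates has a unique Gibbs state at every fugacity. Otherwise it has more than one Gibbs state at every sufficiently large fugacity.
\end{corollary}

\begin{proof}
The gas of bars is a product of irreducible aperiodic Markov chains with finitely many states, so its Gibbs state is unique.

Suppose that $T$ is not a bar. If it has a sliding family, then $m\ge2$, since $m=1$ would give $T=\{0,u,\dots,(k-1)u\}$. Theorem \ref{main} gives at least $m$ states. If $T$ has no sliding family, it has finitely many tilings, all lattice cosets, by Lemma \ref{tilings}. In that case it is known that at large fugacity some Gibbs state agrees with one of the tilings on a given box with probability close to $1$; see \cite[Theorem 2.3 and Section 3.3]{He1}. This state is not translation invariant.
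\end{proof}

2. Let $T^*$ be the mirror image of a chiral polyomino $T$. The energy \eqref{energy} does not distinguish the two, but by Theorem \ref{main} its phases do.

\begin{corollary}[spontaneous resolution]
Suppose that $\{T,T^*\}$ has a sliding family and satisfies {\rm(H1)} and {\rm(H2)}. For fixed $J\ge0$ and $\mu$ large, the extremal periodic Gibbs states come in mirror pairs. In each of them one enantiomer has density at most $Ce^{-c\mu}$.
\end{corollary}

As an example, take the L-shaped molecule $B=\{(0,0),(0,1),(0,2),(1,2)\}$ of \cite{BGP}, and form the oligomer
\[
T=\bigcup_{0\le i<k}\big(B+(i,-i)\big).
\]
By \cite[Lemma 1.1]{BGP}, if copies of $B$ and $B^*$ cover a large square, those away from its boundary belong to one of eight lattice tilings. So for $k\ge2$ there are exactly eight sliding families, and they satisfy (H1) with $m=4$.

In a packing with at most four vacancies, the same lemma shows that the handedness is constant outside a set whose area is bounded independently of $k$. Hence (H2) holds for $k$ large. The eight families are related by symmetries, so there are exactly eight phases. Each modulated phase of \cite{BGP} becomes a continuum of ground states for the oligomers, and gives one homochiral columnar phase at positive temperature.

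\smallskip
3. The theorem also decides between competing kinds of stripes. The skew tetromino $\{(0,0),(0,1),(1,1),(1,2)\}$ forms vertical stripes with arbitrary shifts, which is the degeneracy noted at the end of \cite{BGP}. It is a unimodular image of the $2\times2$ square, so it has two vertical and two diagonal families. Their gaps have two sites, and perimeters $8$ and $6$ respectively. Hence for each $J>0$ and $\mu$ large there are exactly two periodic phases, both diagonal. The vertical stripes have the same zero energy, but give no periodic Gibbs state.

In the same way, parallel $a\times b$ rectangles with $2\le a\le b$ have exactly $a$ periodic phases if $a<b$, and $2a$ if $a=b$. This includes the four phases of \cite{HP} and the case asked for in \cite{He2}.

\smallskip
4. Several questions remain open. If the dominant families are not all related by symmetries, we do not determine which of them belong to $\mathcal S$. Hypothesis (H1) fails, for instance, for the tile with the three rows $\{0,1,2\}$, $\{0,2,4\}$, $\{2,3,4\}$. When rows interlock, shifting a row may cost more than defects which couple neighbouring rows, and we do not know whether Corollary \ref{convex} extends to all such tiles. Finally, (H2) excludes the mixture of the skew tetromino with its mirror image, which can tile the plane together.

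\end{document}
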